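\documentclass[reqno,a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\kk}{{\operatorname{k}}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
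\newcommand{\End}{\operatorname{End}}
\newcommand{\Inc}{\operatorname{Inc}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\vn}{\varnothing}
\newcommand{\arXiv}[1]{\texttt{arXiv:#1}}

\begin{document}
\parindent0mm

\title[Phantoms on products and Grassmannians]
{Phantoms on products of projective lines and on Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all large $n$ we construct an exceptional sequence of length $2^n$ on $(\P^1)^n$ which is not full, and in which all but at most eight members are line bundles. In particular, the derived category of $(\P^1)^n$ contains a phantom. More generally, Kuznetsov's fullness conjecture fails on every sufficiently long product of positive-dimensional varieties with full exceptional sequences. It also fails on every Grassmannian $\Gr(m,N)$ with $m$ and $N-m$ large.
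\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}
Throughout, $\kk$ is an algebraically closed field of characteristic $0$, and varieties are smooth, projective and connected. Consider a variety $X$ whose bounded derived category $\CD(X)$ is generated by an exceptional sequence. Then $K_0(X)$ is free of finite rank, and no exceptional sequence is longer than this rank. A sequence which attains the bound is {\em maximal}, and one which generates $\CD(X)$ is {\em full}. If a maximal sequence is not full, then its orthogonal complement is a {\em phantom}, that is, a nonzero admissible subcategory $\CP$ with
\[
K_0(\CP)=0\quad\mbox{and}\quad\HH_\bullet(\CP)=0.
\]

The first phantoms were found on varieties of general type~\cite{BGKS,GO}. Kuznetsov conjectured that in the presence of one full sequence every maximal sequence is full~\cite[Conjecture 1.10]{KuzICM}, and Krah refuted this on the blow-up of $\P^2$ in ten general points~\cite{Krah}. Phantoms have since been found on further rational surfaces, see for instance~\cite{HLSZ,MXY}, and on an explicit quiver with three vertices~\cite{LS}. Fano examples in every dimension at least four are reported in~\cite[Problem 21]{Problems}.

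\medskip

For toric and homogeneous varieties, the results we know of point the other way. Del Pezzo surfaces have no phantoms~\cite{Pir}. Maximal sequences of line bundles are full on toric varieties of Picard rank two~\cite{AW} and on $(\P^1)^3$~\cite{AA}; the latter paper credits Hille with pointing out that the absence of phantoms on $(\P^1)^3$ is an open problem. They are also full on the flag varieties $\P(\Omega_{\P^\ell})$, by Altmann, Hochenegger and Witt~\cite[Theorem C]{AHW} for $\ell=2$ and by Yang~\cite{Yang} for $\ell\geq3$.

\medskip

We show that for general exceptional sequences, fullness fails on some of the most basic varieties of both kinds. There is an integer $n_0$ for which the following three theorems hold.

\medskip

{\bf Theorem A.}
{\em For $n\geq n_0$ there is an exceptional sequence of length $2^n$ on $(\P^1)^n$ which is not full, and in which all but at most eight members are line bundles. In particular, $\CD((\P^1)^n)$ contains a phantom.}

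\smallskip

We do not know how to dispense with the eight exceptions. The question of~\cite{AA} for sequences consisting of line bundles only is therefore not decided here.

\medskip

{\bf Theorem B.}
{\em Let $X=X_1\times\cdots\times X_n$ with $n\geq n_0$. If every $X_i$ carries an exceptional pair $(E_i',E_i)$ with $\RHom(E_i',E_i)\neq0$, then $\CD(X)$ contains a phantom. If every $X_i$ has positive dimension and a full exceptional sequence, then $X$ has a maximal exceptional sequence which is not full.}

\smallskip

The bound $n_0$ does not depend on the factors. Thus the fullness conjecture fails for the $n_0$-th power of every variety to which it applies, except the point. In particular, it fails for any product of $n_0$ projective spaces, or of $n_0$ of the projective bundles studied in~\cite{AHW}.

\medskip

{\bf Theorem C.}
{\em If $m\geq n_0$ and $N-m\geq n_0$, then the Grassmannian $\Gr(m,N)$ has a maximal exceptional sequence which is not full. In particular, $\CD(\Gr(m,N))$ contains a phantom.}

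\smallskip

So phantoms occur even on homogeneous varieties of Picard rank one.

\medskip

A natural way to put a phantom on a new variety is to embed a category known to contain one. For instance, Orlov embeds every category with a full exceptional sequence into the derived category of an iterated projective bundle~\cite{Orlov}. No such theorem holds for $(\P^1)^n$. There $\RHom(E,F)$ has even dimension for every exceptional pair, which excludes both Krah's surface and the quiver of~\cite{LS}, see Remark~\ref{rem:Parity}. What we can embed are categories in which every space of morphisms has been multiplied by a tensor factor beyond our control. We therefore need a source of phantoms which survives this operation.

\smallskip

It is provided by a criterion in linear algebra. Starting from a full sequence $(A_1,A_0,B_0,B_1)$, we mutate each $B_j$ to the left along only a part $F$ of the morphisms from the $A_i$, and each $A_i$ to the right along a complementary part $G$. A single partial mutation of this kind gives the non-extendable exceptional object of Bondal and Kuznetsov~\cite{KuzJH}, which is also the starting point of~\cite{LS}. We arrange that four of them form an exceptional sequence, although $F$ and $G$ are not sub-bimodules, and this defect prevents fullness. The argument uses no previously known phantom and no computer calculation.

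\subsubsection*{Plan of the paper}
Section~\ref{sec:Prelim} fixes notation for directed categories. Section~\ref{sec:Skew} proves the criterion and constructs data which satisfy it. In Section~\ref{sec:Cubes} we realise these data inside any sufficiently large {\em Kronecker cube}, a notion which covers both the products of Section~\ref{sec:Products} and the Grassmannians of Section~\ref{sec:Grass}. Section~\ref{sec:Remarks} closes with some complements.

\section{Preliminaries}
\label{sec:Prelim}
All triangulated categories come with dg enhancements and have finite-dimensional $\RHom$'s, which we regard as graded vector spaces. Formulae for graded spaces are subject to the Koszul sign rule. As usual, a sequence of exceptional objects $(E_1,\ldots,E_m)$ is exceptional if $\RHom(E_j,E_i)=0$ for $j>i$.

\begin{definition}
A triangulated subcategory $\CS\subseteq\CT$ is a {\em segment} if it is generated by a subsequence of a full exceptional sequence of $\CT$.
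\end{definition}

\begin{lemma}
\label{lem:Segment}
Let $\CS$ be a segment of $\CT$.
\begin{enumerate}
\item[\rm(i)] Every segment of $\CS$ is a segment of $\CT$.
\item[\rm(ii)] If $\CS$ has a maximal exceptional sequence which is not full, then so does $\CT$, and $\CS$ contains a phantom.
\end{enumerate}
\end{lemma}

\begin{proof}
Mutating the remaining members to the right, we obtain a semi-orthogonal decomposition $\CT=\langle\CS,E_1,\ldots,E_r\rangle$ with exceptional $E_i$. Any exceptional sequence of $\CS$ can be continued by the $E_i$, and the result is full if and only if the original sequence generates $\CS$. This gives (i) and the first claim of (ii). Let $\CP\neq0$ be the orthogonal in $\CS$ of a maximal sequence, say of length $m$. Then $\Z^m\cong K_0(\CP)\oplus\Z^m$, and $\kk^m\cong\HH_\bullet(\CP)\oplus\kk^m$ by additivity of Hochschild homology. Hence $\CP$ is a phantom.
\end{proof}

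\begin{definition}
Let $P$ be a finite poset. A {\em $P$-category} is a dg category $\Lambda$ with set of objects $P$ such that $\Lambda(x,x)=\kk$, $\Lambda(x,y)=0$ unless $x\leq y$, and every $\Lambda(x,y)$ has finite-dimensional cohomology. The {\em incidence category} $\Inc(P)$ has $\Inc(P)(x,y)=\kk$ for all $x\leq y$, with composition given by multiplication.
\end{definition}

Modules are covariant dg functors to complexes unless we say otherwise. We write $\CD(\Lambda)$ for the derived category of $\Lambda$-modules with finite-dimensional cohomology. The projectives $\sP_x=\Lambda(x,-)$, the injectives $\Lambda(-,x)^*$ and the simples $\sS_x$ each form a full exceptional sequence when suitably ordered.

\smallskip

Two $P$-categories are {\em equivalent} if they are connected by a chain of quasi-isomorphisms fixing the objects, and of regradings $\Lambda(x,y)\mapsto\Lambda(x,y)[d_y-d_x]$. Equivalent $P$-categories have equivalent derived categories.

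\begin{remark}
\label{rem:Kan}
Let $\Lambda'\subseteq\Lambda$ be a full subcategory. The derived left and right Kan extensions $\CD(\Lambda')\to\CD(\Lambda)$ are fully faithful. The first sends projectives to projectives and the second injectives to injectives. Hence both images are segments.
\end{remark}

We also need the dg quotient of Drinfeld~\cite{Drinfeld}, which takes a finite form in our setting. For $N\subseteq P$ let $\Lambda/N$ be the $(P\setminus N)$-category with
\[
(\Lambda/N)(x,y)=\bigoplus_{r\geq0}\;\bigoplus_{\substack{m_1<\cdots<m_r\\ m_i\in N}}
\Lambda(m_r,y)\otimes\cdots\otimes\Lambda(m_1,m_2)\otimes\Lambda(x,m_1)[r].
\]
The term with $r=0$ is $\Lambda(x,y)$, and the differential is that of the bar complex. Two tensors are composed by concatenating them and multiplying the two adjacent factors. Replacing $\Lambda(x,-)$ by a module $M$ defines a $\Lambda/N$-module $M/N$.

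\begin{lemma}
\label{lem:Quotient}
The functor $M\mapsto M/N$ restricts to an equivalence from the segment
\[
\langle\sP_m\mid m\in N\rangle^\perp=\{M\mid M(m)\mbox{ is acyclic for all }m\in N\}=\langle\sS_x\mid x\notin N\rangle
\]
onto $\CD(\Lambda/N)$. For $M$ in this segment, $M(x)\to(M/N)(x)$ is a quasi-isomorphism for all $x\notin N$.
\end{lemma}

\begin{proof}
The last claim is clear from the definition. Since quotients can be formed one vertex at a time, we may assume $N=\{m\}$. Then $\sP_m/N$ is acyclic, and $\sP_x/N$ is the projective of $\Lambda/N$ at $x$ for $x\neq m$. So for $M\in\sP_m^\perp$ the map $\RHom(M',M)\to\RHom(M'/N,M/N)$ is bijective when $M'$ is projective, and hence for all $M'$. The left mutation of $\sP_x$ through $\sP_m$ lies in $\sP_m^\perp$ and is sent to $\sP_x/N$. Therefore the functor is essentially surjective.
\end{proof}

\section{Skew splittings}
\label{sec:Skew}

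\subsection{A criterion for non-fullness}
Let $H$ be a graded vector space. An {\em $H$-representation} is a pair of graded spaces $X=(X_0,X_1)$ with a map $H\otimes X_0\to X_1$. Suppose that a graded subspace $H'\subseteq H$ acts by zero. We call $X$ {\em free with kernel $H'$} if $(H/H')\otimes X_0\to X_1$ is bijective, and {\em cofree with kernel $H'$} if $X_0\to\Hom(H/H',X_1)$ is bijective.

\begin{lemma}
\label{lem:FreeCofree}
Let $X$ be free with kernel $H'$ and $Y$ cofree with kernel $H''$. If $H=H'\oplus H''$, then the map
\begin{equation}
\label{eq:HomComplex}
\Hom(X_0,Y_0)\oplus\Hom(X_1,Y_1)\to\Hom(H\otimes X_0,Y_1)
\end{equation}
sending $(f_0,f_1)$ to $h\otimes x\mapsto hf_0(x)-f_1(hx)$ is bijective.
\end{lemma}

\begin{proof}
The first summand maps isomorphically onto $\Hom(H'\otimes X_0,Y_1)$, and the second onto $\Hom(H''\otimes X_0,Y_1)$.
\end{proof}

A {\em square} consists of graded spaces $H$, $K$ and $\Phi_{ij}$, $i,j\in\{0,1\}$, with commuting actions
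\[
H\otimes\Phi_{0j}\to\Phi_{1j}\quad\mbox{and}\quad K\otimes\Phi_{i0}\to\Phi_{i1}.
\]
Thus $\Phi_{\bullet j}$ is an $H$-representation and $\Phi_{i\bullet}$ is a $K$-representation. The square of an exceptional sequence $(A_1,A_0,B_0,B_1)$ is given by
\[
H=\RHom(A_1,A_0),\quad K=\RHom(B_0,B_1),\quad\Phi_{ij}=\RHom(A_i,B_j).
\]

\begin{definition}
\label{def:Skew}
A {\em skew splitting} of a square is a decomposition $\Phi_{ij}=F_{ij}\oplus G_{ij}$ into nonzero graded subspaces with the following properties. First, $F$ is stable under $H$ and $G$ is stable under $K$. Second, there are pairwise complementary subspaces $H^0,H^1,H^2\subseteq H$ and pairwise complementary subspaces $K^0,K^1,K^2\subseteq K$ such that
\begin{enumerate}
\item[(i)] $F_{\bullet0}$ and $F_{\bullet1}$ are free with kernels $H^0$ and $H^1$, while $(\Phi/F)_{\bullet0}$ and $(\Phi/F)_{\bullet1}$ are cofree with kernels $H^2$ and $H^0$;
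\item[(ii)] $G_{0\bullet}$ and $G_{1\bullet}$ are free with kernels $K^0$ and $K^1$, while $(\Phi/G)_{0\bullet}$ and $(\Phi/G)_{1\bullet}$ are cofree with kernels $K^2$ and $K^0$.
\end{enumerate}
\end{definition}

These conditions are unaffected if one of the four action maps is multiplied by $-1$. We will therefore identify squares only up to such signs.

\begin{proposition}
\label{prop:Criterion}
Let $(A_1,A_0,B_0,B_1)$ be a full exceptional sequence of $\CT$ whose square has a skew splitting. Then $\CT$ has an exceptional sequence of length four which is not full.
\end{proposition}

\begin{proof}
Let $\CF_j\in\langle A_1,A_0\rangle$ be the cone of the map
\[
F_{0j}\otimes H\otimes A_1\to(F_{0j}\otimes A_0)\oplus(F_{1j}\otimes A_1)
\]
given by evaluation and by minus the action of $H$. Then $\RHom(A_i,\CF_j)=F_{ij}$. The evaluation map to $B_j$ factors through a morphism $\CF_j\to B_j$, which induces the inclusions $F_{ij}\subseteq\Phi_{ij}$. The same construction in $\CT^\op$ yields $\CG_i\in\langle B_0,B_1\rangle$ and $A_i\to\CG_i$, inducing the inclusions $\RHom(\CG_i,B_j)=G_{ij}\subseteq\Phi_{ij}$. Define $L_j$ and $R_i$ by the triangles
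\[
\CF_j\to B_j\to L_j\quad\mbox{and}\quad R_i\to A_i\to\CG_i.
\]
Then $\RHom(A_i,L_j)=(\Phi/F)_{ij}$ and $\RHom(R_i,B_j)=(\Phi/G)_{ij}$. We claim that $(L_0,L_1,R_1,R_0)$ is the required sequence.

\medskip

By the definition of $\CF_j$, the space $\RHom(\CF_j,L_{j'})$ vanishes if~\eqref{eq:HomComplex} is bijective for $X=F_{\bullet j}$ and $Y=(\Phi/F)_{\bullet j'}$. Lemma~\ref{lem:FreeCofree} and condition (i) thus give
\begin{equation}
\label{eq:FL}
\RHom(\CF_j,L_{j'})=0\quad\mbox{for }j\geq j'.
\end{equation}
Since also $\RHom(B_j,\CF_{j'})=0$, we obtain
\[
\RHom(L_j,L_{j'})=\RHom(B_j,L_{j'})=\RHom(B_j,B_{j'})\quad\mbox{for }j\geq j'.
\]
So $(L_0,L_1)$ is an exceptional pair. By condition (ii) and the same argument in $\CT^\op$, so is $(R_1,R_0)$. Next, $\RHom(\CG_i,\CF_j)=0$ gives $\RHom(R_i,\CF_j)=F_{ij}$. The map from this space to $\RHom(R_i,B_j)=\Phi_{ij}/G_{ij}$ is bijective because $\Phi_{ij}=F_{ij}\oplus G_{ij}$. Hence $\RHom(R_i,L_j)=0$, and the sequence is exceptional.

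\medskip

Suppose that it is full. By~\eqref{eq:FL} we then have $\CF_1\in\langle R_1,R_0\rangle$, so there is a triangle
\[
M_0\otimes R_0\to\CF_1\to M_1\otimes R_1
\]
with graded vector spaces $M_1$ and $M_0=\RHom(R_0,\CF_1)=F_{01}\neq0$. The right adjoint to the inclusion of $\langle B_0,B_1\rangle$ kills $\CF_1$ and sends $R_i$ to $\CG_i[-1]$. Hence $M_0\otimes\CG_0\cong M_1\otimes\CG_1[-1]$. Applying $\RHom(-,B_\bullet)$, we see that the $K$-representations $M_0^*\otimes G_{0\bullet}$ and $M_1^*\otimes G_{1\bullet}$ agree up to a shift. But $K^1$ acts by zero on the second, whereas $K^1\otimes G_{00}\to G_{01}\neq0$ is bijective. This is a contradiction.
\end{proof}

\subsection{Existence}

\begin{proposition}
\label{prop:Square}
There is a square with a skew splitting which is concentrated in degree zero and defined over $\Q$.
\end{proposition}

\begin{proof}
Put
\[
U=\Q^2,\quad K=U\oplus U,\quad Z=K^*\otimes U\otimes U,\quad H=Z\oplus Z.
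\]
For $h=(h_0,h_1)\in H$ let $h_2=h_0+h_1$. The three subspaces $H^\nu=\{h\mid h_\nu=0\}$ are pairwise complementary. Define $\kappa_\nu$ for $\kappa\in K$ and $K^\nu\subseteq K$ in the same way. With $F_{ij}$ as the first and $G_{ij}$ as the second summand, let
\[
\begin{array}{ll}
\Phi_{00}=U^*\oplus Z^*,&\Phi_{01}=\Q\oplus(Z^*\otimes U),\\[2pt]
\Phi_{10}=(Z\otimes U^*)\oplus\Q,\quad&\Phi_{11}=Z\oplus U.
\end{array}
\]
The actions involve bilinear maps $\alpha_h\colon Z^*\times U\to Z$ and $\beta_\kappa\colon U^*\times Z\to U$, linear in $h$ and $\kappa$, which we choose below. For $\eta\in U^*$, $\zeta\in Z^*$, $u\in U$, $z\in Z$ and $c\in\Q$ set
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{lrcl}
h\colon\Phi_{00}\to\Phi_{10},&(\eta,\zeta)&\mapsto&\big(h_0\otimes\eta+\alpha_h(\zeta,-),\;\zeta(h_2)\big),\\
h\colon\Phi_{01}\to\Phi_{11},&(c,\zeta\otimes u)&\mapsto&\big(c\,h_1+\alpha_h(\zeta,u),\;\zeta(h_0)u\big),\\
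\kappa\colon\Phi_{00}\to\Phi_{01},&(\eta,\zeta)&\mapsto&\big(\eta(\kappa_2),\;\zeta\otimes\kappa_0+\beta_\kappa(\eta,-)\big),\\
\kappa\colon\Phi_{10}\to\Phi_{11},&(z\otimes\eta,c)&\mapsto&\big(\eta(\kappa_0)z,\;c\,\kappa_1+\beta_\kappa(\eta,z)\big).
\end{array}
\]
The conditions of Definition~\ref{def:Skew} can be read off from these formulae, whatever $\alpha$ and $\beta$ are. It remains to make the actions commute.

\medskip

Both $h\kappa$ and $\kappa h$ send $(\eta,0)$ to a vector with second component $\beta_\kappa(\eta,h_0)$, and $(0,\zeta)$ to a vector with first component $\alpha_h(\zeta,\kappa_0)$. The remaining components agree if and only if
\begin{align}
\textstyle\sum_a\alpha_h\big(z^a,\beta_\kappa(\eta,z_a)\big)&=\eta(\kappa_0)h_0-\eta(\kappa_2)h_1,\label{eq:E1}\\
\textstyle\sum_b\beta_\kappa\big(u^b,\alpha_h(\zeta,u_b)\big)&=\zeta(h_0)\kappa_0-\zeta(h_2)\kappa_1,\label{eq:E2}
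\end{align}
where $(z_a),(z^a)$ and $(u_b),(u^b)$ are dual bases. We take the tautological map
\[
\beta_\kappa(\eta,\xi\otimes u\otimes u')=\xi(\kappa)\,\eta(u)\,u'.
\]
For fixed $h$, \eqref{eq:E1} and~\eqref{eq:E2} are then linear equations for $\alpha_h\in Z\otimes Z\otimes U^*$. Consider a pure tensor $\alpha_h(\zeta,-)=\zeta(z)\,z'\otimes\vartheta$ with $z=\xi\otimes u\otimes u'$ and $z'=\xi'\otimes v\otimes v'$. The two left-hand sides become
\[
\vartheta(u')\cdot\xi(\kappa)\,\eta(u)\,z'\quad\mbox{and}\quad\vartheta(v)\cdot\zeta(z)\,\xi'(\kappa)\,v'.
\]
So the equations prescribe the image of $\alpha_h$ under the tensor product of the identity in the factors $\xi,u,\xi',v'$ with
\[
U\otimes U\otimes U^*\to U\oplus U,\quad u'\otimes v\otimes\vartheta\mapsto\big(\vartheta(u')v,\,\vartheta(v)u'\big).
\]
This map is surjective: if $u',v$ is any basis of $U$, then the two vectors $\vartheta$ of the dual basis yield $(v,0)$ and $(0,u')$. Hence we can solve for $\alpha_h$ on a basis of $H$ and extend linearly.
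\end{proof}

\subsection{Inflation}
\label{subsec:Inflation}
From now on we fix the square $(H,K,\Phi)$ of Proposition~\ref{prop:Square} together with its skew splitting. Let $V$, $V'$ and $W$ be arbitrary nonzero graded vector spaces of finite dimension. Evaluation of endomorphisms makes
\[
V_\bullet=(\End V,\,V)\quad\mbox{and}\quad V^\circ_\bullet=(\kk\cdot\id,\,V)\subseteq V_\bullet
\]
into $V$-representations. The first is cofree and the second is free, both with kernel $0$. The spaces $\Phi_{ij}\otimes V_i\otimes V'_j\otimes W$ form a square for $H\otimes V$ and $K\otimes V'$. Inside it, let $\Phi^+_{ij}=F^+_{ij}\oplus G^+_{ij}$, where
\[
F^+_{ij}=F_{ij}\otimes V_i^\circ\otimes V_j'\otimes W\quad\mbox{and}\quad
G^+_{ij}=G_{ij}\otimes V_i\otimes V_j'^{\,\circ}\otimes W.
\]
We call $(H\otimes V,K\otimes V',\Phi^+)$ the {\em inflation} of our square by $(V,V',W)$.

\begin{lemma}
\label{lem:Inflation}
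The inflation is a square, and $F^+\oplus G^+$ is a skew splitting of it.
\end{lemma}

\begin{proof}
The space $H\otimes V$ maps $F^+_{0j}$ to $F^+_{1j}$, and $G^+_{0j}$ to $\Phi_{1j}\otimes V\otimes V_j'^{\,\circ}\otimes W\subseteq\Phi^+_{1j}$. Up to tensor factors which take no part in the action, we have
\[
F^+_{\bullet j}=F_{\bullet j}\otimes V^\circ_\bullet\quad\mbox{and}\quad(\Phi^+/F^+)_{\bullet j}=(\Phi/F)_{\bullet j}\otimes V_\bullet.
\]
A tensor product of free representations is free, and one of cofree representations is cofree. So (i) holds for the subspaces $H^\nu\otimes V$. The statements for $K\otimes V'$ follow by symmetry.
\end{proof}

\section{Kronecker cubes}
\label{sec:Cubes}
Let $2^{[n]}$ be the poset of subsets of $[n]=\{1,\ldots,n\}$. We write disjoint unions by juxtaposition, so that for instance $12=\{1,2\}$.

\begin{definition}
\label{def:Cube}
A {\em Kronecker $n$-cube} is a $2^{[n]}$-category $\CK$ with zero differential which satisfies the following two conditions.
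\begin{enumerate}
\item[(K1)] For $S\subseteq T\subseteq T'$ we have $\CK(S,T)\neq0$, and the composition map $\CK(T,T')\otimes\CK(S,T)\to\CK(S,T')$ is bijective.
\item[(K2)] For pairwise disjoint $S$, $I$, $J$, consider the isomorphism
\[
\theta\colon\CK(SJ,SIJ)\otimes\CK(S,SJ)\to\CK(SI,SIJ)\otimes\CK(S,SI)
\]
given by (K1). Then its partial transpose
\[
\mu\colon\CK(S,SJ)\otimes\CK(S,SI)^*\to\Hom\big(\CK(SJ,SIJ),\CK(SI,SIJ)\big),
\]
defined by $\mu(a\otimes\varphi)(b)=(\id\otimes\varphi)\,\theta(b\otimes a)$, is bijective.
\end{enumerate}
\end{definition}

\begin{remark}
\label{rem:Cube}
If $I$ or $J$ is split into two parts, then $\mu$ is the composite of the two corresponding partial transposes, each tensored with an identity. So it suffices to check (K2) for singletons $I$ and $J$.

\smallskip

The restriction of a Kronecker cube to an interval of $2^{[n]}$ is a Kronecker cube. So is its restriction to the unions of blocks of a partition of $[n]$. Finally, $\CK^\op$ is a Kronecker cube when relabelled by taking complements, since its maps $\mu$ are the duals of those of $\CK$.
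\end{remark}

For $N\subseteq Q\subseteq2^{[n]}$ put
\[
\CD_\CK(Q,N)=\langle\sP_S\mid S\in Q\rangle\cap\langle\sP_S\mid S\in N\rangle^\perp\subseteq\CD(\CK).
\]
By Remark~\ref{rem:Kan} and Lemma~\ref{lem:Quotient}, this is a segment equivalent to $\CD(\CK|_Q/N)$. The rest of the section is devoted to the following theorem.

\begin{theorem}
\label{thm:Cube}
There are an integer $n_0$ and subsets $N\subseteq Q\subseteq2^{[n_0]}$ with $|Q\setminus N|=8$ which have the following property. For every Kronecker $n$-cube $\CK$ with $n\geq n_0$, the segment $\CD_\CK(Q,N)$ has a maximal exceptional sequence which is not full.
\end{theorem}

\subsection{Segre products}
Let $P\subseteq2^{[n]}$ be a subposet, $\Lambda$ a $P$-category and $\CK$ a Kronecker $n$-cube. The {\em Segre product} $\Lambda\circ\CK$ is the $P$-category with
\[
(\Lambda\circ\CK)(x,y)=\Lambda(x,y)\otimes\CK(x,y).
\]
It respects equivalence of $P$-categories. Moreover $\Inc(P)\circ\CK=\CK|_P$, and (K1) implies
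\begin{equation}
\label{eq:SegreQuot}
(\Lambda\circ\CK)/N\cong(\Lambda/N)\circ\CK.
\end{equation}

\begin{proposition}
\label{prop:Segre}
Let $P\subseteq2^{[r]}$, and let $\Lambda$ be a $P$-category defined over $\Q$. Then there are a decomposition $[n]=I_1\sqcup\cdots\sqcup I_r$ and subsets $N\subseteq Q\subseteq2^{[n]}$ with $|Q\setminus N|=|P|$ such that
\[
\CD_\CK(Q,N)\cong\CD(\Lambda\circ\overline\CK)
\]
for every Kronecker $n$-cube $\CK$. Here $\overline\CK$ is the $r$-cube obtained by restricting $\CK$ to the unions of the $I_i$.
\end{proposition}

The proof rests on the classical link between incidence algebras and order complexes, cf.~\cite{Cibils}. For a finite poset $\Sigma$, let $\widetilde C(\Sigma)$ be the reduced rational chain complex of its order complex. The next two lemmas are stated over $\Q$.

\begin{lemma}
\label{lem:Realise}
Let $R$ be a finite poset and $Y$ a contravariant $\Inc(R)$-module with finite-dimensional cohomology. Then there are a finite poset $\Sigma$ and a monotone map $\ell\colon\Sigma\to R$ such that a shift of $Y$ is quasi-isomorphic to the module
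\[
q\mapsto\widetilde C(\Sigma_q),\quad\mbox{where }\Sigma_q=\{\sigma\in\Sigma\mid q\leq\ell(\sigma)\}.
\]
\end{lemma}

\begin{proof}
Let $\Q_{\leq r}$ be the module represented by $r\in R$. In the derived category, $Y$ is obtained from $Y_0=0$ in finitely many steps, where $Y_{i+1}$ is the cone of a morphism $\Q_{\leq r}[e]\to Y_i$. Such a morphism is a class in the homology group $H_e(Y_i(r))$. After shifting $Y$, all the degrees $e$ lie in an interval $[d,2d]$ with $d\geq1$. We realise the $Y_i$ successively, in such a way that all $\Sigma_q$ are $d$-connected. For $Y_0$ take $\Sigma=R$ and $\ell=\id$; each $\Sigma_q$ has a least element and is contractible.

\smallskip

Suppose that $\Sigma$ realises $Y_i$. For a $d$-connected space, the Hurewicz map $\pi_e\otimes\Q\to H_e(-,\Q)$ is surjective when $e\leq2d$~\cite{KK}. So a nonzero multiple of the next class is represented by a map from the $e$-sphere to $\Sigma_r$. Passing to a multiple does not change the cone. By simplicial approximation, the map comes from a monotone map $f\colon\Delta\to\Sigma_r$, where $\Delta$ is the face poset of a triangulated $e$-sphere.

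\smallskip

Enlarge $\Sigma$ to $\Sigma\sqcup\Delta\sqcup\{c\}$. For $s\in\Delta$ and $\sigma\in\Sigma$ put $s<c$, and put $s<\sigma$ if $f(s)\leq\sigma$. Let $\ell=r$ on the new elements. If $q\not\leq r$, then $\Sigma_q$ does not change. If $q\leq r$, then the new order complex is the union of those of $\Sigma_q\sqcup\Delta$ and $\Delta\sqcup\{c\}$ along $\Delta$. The first retracts by deformation onto $\Sigma_q$ via $f$, naturally in $q$, and the second is a cone. Thus we have attached an $(e+1)$-cell along $f$ exactly for $q\leq r$. This preserves $d$-connectedness and realises $Y_{i+1}$.
\end{proof}

\begin{lemma}
\label{lem:Poset}
Let $P$ be a finite poset and $\Lambda$ a $P$-category. Then there is a finite poset $Q$, containing $P$ with its induced order, such that $\Lambda$ is equivalent to $\Inc(Q)/(Q\setminus P)$. Moreover, there are maps $\lo,\hi\colon Q\to P$ such that for $x\in P$ and $q\in Q$,
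\begin{equation}
\label{eq:LoHi}
x\leq q\iff x\leq\lo(q)\qquad\mbox{and}\qquad q\leq x\iff\hi(q)\leq x.
\end{equation}
\end{lemma}

\begin{proof}
Note that~\eqref{eq:LoHi} forces $\lo$ and $\hi$ to be monotone and to fix $P$. We use induction on $|P|$, the empty case being trivial. Let $y\in P$ be maximal, let $Q'$ be the poset obtained for the restriction of $\Lambda$ to $P'=P\setminus\{y\}$, and put $N'=Q'\setminus P'$.

\smallskip

The category $\Lambda$ is obtained from $\Lambda|_{P'}$ by adjoining $y$ along the contravariant module $\Lambda(-,y)$, which vanishes outside $\{x\mid x<y\}$. Up to equivalence, $\Lambda$ depends only on the quasi-isomorphism class of this module up to shift. We may also transport the module along an equivalence of $P'$-categories. Hence we may assume $\Lambda|_{P'}=\Inc(Q')/N'$. By Lemma~\ref{lem:Quotient} for the opposite category, $\Lambda(-,y)\cong Y/N'$ for a contravariant $\Inc(Q')$-module $Y$ which is acyclic outside $\{x\in P'\mid x<y\}$. The set
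\[
R=\{q\in Q'\mid\hi(q)<y\}
\]
is downward closed and contains these $x$, so we can take $Y$ to be zero outside $R$.

\smallskip

Let $\ell\colon\Sigma\to R$ be given by Lemma~\ref{lem:Realise}, and put $Q=Q'\sqcup\Sigma\sqcup\{y\}$. To the orders of $Q'$ and $\Sigma$ we add the relations
\[
q<\sigma\mbox{ if }q\leq\ell(\sigma),\qquad\sigma<y,\qquad q<y\mbox{ if }q\in R
\]
for $q\in Q'$ and $\sigma\in\Sigma$. This defines a partial order. It satisfies~\eqref{eq:LoHi} with $\lo(\sigma)=\lo(\ell(\sigma))$, $\hi(\sigma)=y$ and $\lo(y)=\hi(y)=y$. By the definition of the quotient, $\Inc(Q)/\Sigma$ is obtained from $\Inc(Q')$ by adjoining $y$ along the module with values $\widetilde C(\Sigma_q)[1]$ on $R$ and zero elsewhere. This module is quasi-isomorphic to a shift of $Y$. Dividing further by $N'$ gives a $P$-category equivalent to $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Segre}]
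Take $Q$ from Lemma~\ref{lem:Poset} and let $N=Q\setminus P$. Identify $[n]$ with the set of pairs $(q,i)$ where $q\in Q$ and $i\in\hi(q)\subseteq[r]$. Let $I_i$ consist of the pairs with second entry $i$. The map
\[
\iota\colon Q\to2^{[n]},\quad\iota(q')=\{(q,i)\in[n]\mid q\leq q'\mbox{ or }i\in\lo(q')\}
\]
is monotone. If $q\not\leq q'$, then $\hi(q)\not\subseteq\lo(q')$, and any $i\in\hi(q)\setminus\lo(q')$ gives $(q,i)\in\iota(q)\setminus\iota(q')$. So $\iota$ identifies $Q$ with a subposet of $2^{[n]}$. For $x\in P$, the relation $q\leq x$ implies $\hi(q)\subseteq x$, whence $\iota(x)=\bigcup_{i\in x}I_i$. By~\eqref{eq:SegreQuot}, $\CK|_Q/N\cong(\Inc(Q)/N)\circ\overline\CK$, and this is equivalent to $\Lambda\circ\overline\CK$.
\end{proof}

\subsection{Producing endomorphism algebras}
In a Segre product, the spaces $\CK(x,y)$ occur linearly. The inflation also involves $\End V$, and we create this factor by two Kan extensions. This is the only step which uses (K2).

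\medskip

Let $\Gamma_H$ be the $2^{[2]}$-category with
\[
\Gamma_H(\vn,x)=H^*\mbox{ for }x\neq\vn\quad\mbox{and}\quad\Gamma_H(x,x')=\kk\mbox{ for }\vn\neq x\subseteq x',
\]
where composition is scalar multiplication. Let $\CK$ be a Kronecker $2$-cube. Thanks to (K1), a $\Gamma_H\circ\CK$-module $M$ defines a contravariant $\Gamma_H$-module
\[
M^\flat(x)=\big(\CK(x,12)\otimes M(x)\big)^*.
\]
Put $V=\CK(\vn,1)^*$ and $W_1=\CK(1,12)^*$. The full subcategory $\Theta\subseteq\Gamma_H\circ\CK$ on the objects $\vn$ and $1$ is a Kronecker quiver. A $\Theta$-module is a pair $M=(M_\vn,M_1)$ with a map $H^*\otimes V^*\otimes M_\vn\to M_1$, or dually $\delta\colon M_1^*\to H\otimes V\otimes M_\vn^*$.

\begin{lemma}
\label{lem:Copy}
There is an exact functor $c$ from $\Theta$-modules to $\Gamma_H\circ\CK$-modules which identifies $\CD(\Theta)$ with a segment of $\CD(\Gamma_H\circ\CK)$, and for which there are natural isomorphisms
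\begin{align*}
(cM)^\flat(12)&=M_1^*\otimes W_1,\\
(cM)^\flat(2)&=\End V\otimes M_1^*\otimes W_1,\\
(cM)^\flat(\vn)&=V\otimes M_\vn^*\otimes W_1.
\end{align*}
Omitting $W_1$, the element $1\in\Gamma_H(2,12)$ acts by $m\mapsto\id\otimes m$, and $\psi\in\Gamma_H(\vn,2)=H^*$ acts by $\varphi\otimes m\mapsto(\psi\otimes\varphi\otimes\id)\,\delta(m)$.
\end{lemma}

\begin{proof}
Take the left Kan extension to the objects $\vn,1,12$, followed by the right Kan extension to all four objects. This keeps $M_\vn$ and $M_1$ and adds
\[
cM(12)=\CK(1,12)\otimes M_1\quad\mbox{and}\quad cM(2)=\Hom\big(\CK(2,12),cM(12)\big).
\]
Indeed, by (K1) the first formula is right adjoint to nothing but restriction on the projectives $\sP_\vn$ and $\sP_1$, that is, it extends them to the corresponding projectives. The second holds because $12$ is the only object above $2$. Both steps are exact, so the first claim follows from Remark~\ref{rem:Kan} and Lemma~\ref{lem:Segment}.

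\smallskip

By (K2), $\mu$ identifies $cM(2)$ with $\CK(\vn,2)\otimes\Hom(V^*,M_1)$. Under this identification, $\psi\otimes a\in H^*\otimes\CK(\vn,2)$ sends $m\in M_\vn$ to $a\otimes\psi^\sharp(m)$, where $\psi^\sharp\colon M_\vn\to\Hom(V^*,M_1)$ is adjoint to the structure map of $M$. Now use
\[
\CK(2,12)\otimes\CK(\vn,2)=\CK(\vn,12)=\CK(1,12)\otimes V^*.
\]
The diagram $x\mapsto\CK(x,12)\otimes cM(x)$ on the objects $\vn,2,12$ becomes the tensor product of $\CK(1,12)$ with
\[
V^*\otimes M_\vn\xrightarrow{\;\id\otimes\psi^\sharp\;}V^*\otimes\Hom(V^*,M_1)\xrightarrow{\;\mathrm{ev}\;}M_1.
\]
Dualising gives the result.
\end{proof}

\subsection{A category with eight objects}
We now glue $\Gamma_H$ to $\Gamma_K^\op$ along a bimodule which encodes our square. To each of the eight summands $X$ of $\Phi$ we assign an object $p(X)=(x,y)$ of $\Gamma_H\otimes\Gamma_K$:
\[
\renewcommand{\arraystretch}{1.25}
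\begin{array}{c|cccc}
ij&00&10&01&11\\\hline
p(F_{ij})&(12,2)&(\vn,2)&(12,\vn)&(\vn,\vn)\\
p(G_{ij})&(2,12)&(\vn,12)&(2,\vn)&(\vn,\vn)
\end{array}
\]
For a contravariant $\Gamma_H\otimes\Gamma_K$-module $D$ put
\[
C^{ij}(D)=\big(F_{ij}\otimes D(p(F_{ij}))\big)\oplus\big(G_{ij}\otimes D(p(G_{ij}))\big).
\]
Consider a nonzero component $X\to X'$ of the action of $H$, and let $p(X)=(x,y)$. Since $F$ is stable under $H$, the table shows that $x\neq\vn$ and $p(X')=(\vn,y')$, where either $y'=y$ or $(y',y)=(2,12)$. In both cases the space of morphisms from $p(X')$ to $p(X)$ is $H^*$. So dual bases $(e_a),(e^a)$ of $H$ and $H^*$ define a map
\[
\textstyle d_H=\sum_ae_a\otimes e^a\colon C^{0j}(D)\to C^{1j}(D).
\]
Since $G$ is stable under $K$, we obtain $d_K\colon C^{i0}(D)\to C^{i1}(D)$ in the same way. On a summand $X\otimes D(p(X))$ of $C^{00}(D)$, the two composites are given by the two maps $H\otimes K\otimes X\to\Phi_{11}$, combined with the morphisms $H^*\otimes K^*$ from $(\vn,\vn)$ to $p(X)$. Hence $d_Hd_K=d_Kd_H$. By the Yoneda lemma, the total complex has the form
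\[
C(D)=\Hom(\Psi,D)
\]
for a bounded complex $\Psi$ of finite sums of representable modules, defined over $\Q$.

\medskip

For $y\subseteq[2]$ put $\bar y=[5]\setminus\{6-i\mid i\in y\}$. Let $P=P'\sqcup P''\subseteq2^{[5]}$, where
\[
P'=2^{[2]}\quad\mbox{and}\quad P''=\{\bar y\mid y\subseteq[2]\}=\{123,\,1234,\,1235,\,12345\}.
\]
We define a $P$-category $\Lambda$ by
\[
\Lambda(x,x')=\Gamma_H(x,x'),\quad\Lambda(x,\bar y)=\Psi(x,y),\quad\Lambda(\bar y',\bar y)=\Gamma_K(y,y').
\]

\begin{proposition}
\label{prop:Eight}
For every Kronecker $5$-cube $\CK$, the category $\CD(\Lambda\circ\CK)$ has a segment generated by an exceptional sequence $(A_1,A_0,B_0,B_1)$ whose square is an inflation of $(H,K,\Phi)$.
\end{proposition}

\begin{proof}
By Remark~\ref{rem:Cube}, $\CK'=\CK|_{P'}$ and $\CK''(y,y')=\CK(\bar y',\bar y)$ are Kronecker $2$-cubes. Let $M$ be a $\Gamma_H\circ\CK'$-module and $M'$ a $\Gamma_K\circ\CK''$-module, both finite-dimensional. Extending by zero, we regard $M$ and the dual $M'^*$ as $\Lambda\circ\CK$-modules supported on $P'$ and $P''$, respectively. The modules of these two kinds give a semi-orthogonal decomposition
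\begin{equation}
\label{eq:SOD}
\CD(\Lambda\circ\CK)=\big\langle\CD(\Gamma_H\circ\CK'),\;\CD(\Gamma_K\circ\CK'')^\op\big\rangle.
\end{equation}
With $W_0=\CK(12,123)^*$, we claim that there is a natural isomorphism
\begin{equation}
\label{eq:Gluing}
\RHom(M,M'^*)\cong C(M^\flat\otimes M'^\flat)\otimes W_0[-1].
\end{equation}
The left Kan extension of $M$ from $P'$ to $P$ has vanishing $\RHom$ to $M'^*$. It surjects onto $M$, and the kernel is the tensor product of $M$ with the bimodule $\Psi(x,y)\otimes\CK(x,\bar y)$. By (K1), a summand of $\Psi$ represented by $(x,y)$ contributes the projective module $\sP_{\bar y}\otimes\CK(x,\bar y)\otimes M(x)$ to this kernel. In particular, no further resolution is needed. The space of homomorphisms from this projective to $M'^*$ is
\[
\big(M'(y)\otimes\CK(123,\bar y)\otimes\CK(12,123)\otimes\CK(x,12)\otimes M(x)\big)^*
=M^\flat(x)\otimes M'^\flat(y)\otimes W_0.
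\]
This identification is natural in $(x,y)$, which proves~\eqref{eq:Gluing}.

\medskip

Apply Lemma~\ref{lem:Copy} to both components of~\eqref{eq:SOD}. We obtain functors $c$, $c'$ and spaces $V,W_1$ and $V',W_1'$. The simple modules of the two Kronecker quivers give an exceptional sequence
\[
A_1=c\,\sS_\vn[-1],\quad A_0=c\,\sS_1,\quad B_0=(c'\sS_1)^*,\quad B_1=(c'\sS_\vn)^*[1].
\]
It generates a segment, and $\RHom(A_1,A_0)=H\otimes V$, $\RHom(B_0,B_1)=K\otimes V'$. Up to the factor $W_1$, the values at $12$, $2$, $\vn$ are
\[
(\kk,\,\End V,\,0)\mbox{ for }(c\,\sS_1)^\flat\quad\mbox{and}\quad(0,\,0,\,V)\mbox{ for }(c\,\sS_\vn)^\flat,
\]
and similarly for $c'$. Hence only the term $C^{ij}$ of~\eqref{eq:Gluing} contributes to $\RHom(A_i,B_j)$. Comparing the table with Subsection~\ref{subsec:Inflation} gives
\[
\RHom(A_i,B_j)=F^+_{ij}\oplus G^+_{ij}\quad\mbox{with }W=W_1\otimes W_1'\otimes W_0[-1].
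\]

\smallskip

It remains to identify the actions. A homogeneous element $h\otimes v\in H\otimes V$ classifies the extension $M$ of a shift of $\sS_\vn$ by $\sS_1$ with $\delta(1)=h\otimes v$. Composition with $h\otimes v$ is the connecting homomorphism obtained by applying $\RHom(c(-),B_j)$ to this extension. The complex in~\eqref{eq:Gluing} is exact as a functor of $M$, so up to sign this is the map $d_H\colon C^{0j}\to C^{1j}$ for $cM$. By Lemma~\ref{lem:Copy}, that map acts by $h$ on $\Phi$ and evaluates elements of $\kk\cdot\id\subseteq\End V$ or $\End V$ at $v$. On the factor coming from $V'$ it is the identity or the inclusion $\kk\cdot\id\subseteq\End V'$. This is the action of $h\otimes v$ on $\Phi^+$. The action of $K\otimes V'$ is found in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cube}]
Apply Proposition~\ref{prop:Segre} to $P\subseteq2^{[5]}$ and $\Lambda$, and call the resulting integer $n_0$. For $n>n_0$ we restrict $\CK$ to $2^{[n_0]}$, which does not change $\CK|_Q/N$. By Proposition~\ref{prop:Eight} and Lemma~\ref{lem:Inflation}, the category $\CD_\CK(Q,N)\cong\CD(\Lambda\circ\overline\CK)$ has a segment which satisfies the hypothesis of Proposition~\ref{prop:Criterion}. Lemma~\ref{lem:Segment} finishes the proof.
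\end{proof}

\section{Products}
\label{sec:Products}
Let $X=X_1\times\cdots\times X_n$, and let $(E_i',E_i)$ be an exceptional pair on $X_i$ with $V_i=\RHom(E_i',E_i)\neq0$. For $S\subseteq[n]$ let $E_S$ be the exterior tensor product of the $E_i'$, $i\in S$, and the $E_i$, $i\notin S$. By the K\"unneth formula,
\[
\textstyle\CK(S,T):=\RHom(E_T,E_S)=\bigotimes_{i\in T\setminus S}V_i\quad\mbox{if }S\subseteq T,
\]
and this space is zero otherwise.

\begin{lemma}
\label{lem:ProductCube}
$\CK$ is a Kronecker $n$-cube, and there is a fully faithful functor $\CD(\CK)\to\CD(X)$ sending $\sP_S$ to $E_S$.
\end{lemma}

\begin{proof}
Condition (K1) is clear. Each $\theta$ interchanges two tensor factors, so $\mu$ is the canonical isomorphism of the form $A\otimes B^*\to\Hom(B,A)$, and (K2) holds. Cocycles representing a basis of $V_i$ define a quasi-isomorphism from the graded Kronecker quiver with arrow space $V_i$ to the dg category on $E_i'$ and $E_i$. The tensor product of these quasi-isomorphisms identifies $\CK^\op$ with the dg category on the $E_S$.
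\end{proof}

\begin{proof}[Proof of Theorem B]
The image of $\CD(\CK)$ is generated by an exceptional sequence and is therefore admissible. By Theorem~\ref{thm:Cube} and Lemma~\ref{lem:Segment} it contains a phantom.

\smallskip

Now suppose that $X_i$ has positive dimension and a full exceptional sequence. The members of this sequence are not pairwise orthogonal, for otherwise every object of $\CD(X_i)$ would be a direct sum of exceptional objects, which is false for a skyscraper sheaf. So we can choose $E_i'$ and $E_i$ among them. The $E_S$ then belong to the product sequence on $X$, which is full. Hence $\CD(\CK)$ is a segment of $\CD(X)$, and Lemma~\ref{lem:Segment} applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $X_i=\P^1$ and $(E_i',E_i)=(\CO(-1),\CO)$. We identify subsets of $[n]$ with their indicator vectors in $\operatorname{Pic}(X)=\Z^n$, so that $E_S=\CO(-S)$. Let $M_1,\ldots,M_8$ be the sequence in $\CD_\CK(Q,N)$ given by Theorem~\ref{thm:Cube}, and consider
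\[
M_1,\ldots,M_8,\quad\big(\CO(-S)\big)_{S\in N},\quad\big(\CO(T)\big)_{T\in2^{[n]}\setminus Q}.
\]
Here the sets $S$ are ordered by decreasing and the sets $T$ by increasing cardinality, so that each of the three blocks is exceptional. There are no morphisms from the second block to the first by the definition of $\CD_\CK(Q,N)$. Both of these blocks lie in the subcategory generated by the $\CO(-S)$, $S\in Q$. For $S\in Q$ and $T\notin Q$ the vector $-S-T$ has an entry $-1$, whence $\RHom(\CO(T),\CO(-S))=0$.

\smallskip

We thus have an exceptional sequence of length $8+|N|+2^n-|Q|=2^n$. Its right orthogonal contains the right orthogonal of $M_1,\ldots,M_8$ in $\CD_\CK(Q,N)$, which is not zero.
\end{proof}

\section{Grassmannians}
\label{sec:Grass}
Let $X=\Gr(m,N)$ with tautological subbundle $\CU$ of rank $m$, and put $V=H^0(X,\CU^*)$, a space of dimension $N$. By Kapranov's theorem~\cite{Kapranov}, the Schur functors $\Sigma^\lambda\CU$ form a full and strongly exceptional sequence, where $\lambda$ runs through the Young diagrams with at most $m$ rows and $N-m$ columns.

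\medskip

Let $1\leq n\leq\min(m,N-m)$. For $S\subseteq[n]$, let $\lambda(S)$ be obtained from the staircase $(n-1,n-2,\ldots,1,0)$ by adding one box to each row $i\in S$. This is one of Kapranov's diagrams. The box added to row $i$ has content $n+1-2i$, and no two added boxes share a row or a column. Put
\[
\CK(S,T)=\Hom(\Sigma^{\lambda(T)}\CU,\Sigma^{\lambda(S)}\CU)=\Hom(\Sigma^{\lambda(S)}\CU^*,\Sigma^{\lambda(T)}\CU^*).
\]

\begin{proposition}
\label{prop:GrassCube}
$\CK$ is a Kronecker $n$-cube.
\end{proposition}

\begin{proof}
Let $E=\kk^m$. Then $X$ is the quotient by $\GL(E)$ of the set of surjections in $\Hom(V,E)$, whose complement has codimension $N-m+1\geq2$. So morphisms $\Sigma^\lambda\CU^*\to\Sigma^\nu\CU^*$ are equivariant polynomial maps $\Hom(V,E)\to\Hom(\Sigma^\lambda E,\Sigma^\nu E)$. With $t=|\nu|-|\lambda|$ this gives
\[
\Hom(\Sigma^\lambda\CU^*,\Sigma^\nu\CU^*)=M^{\nu/\lambda}\otimes_{\mathfrak S_t}V^{\otimes t},\quad
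M^{\nu/\lambda}=\Hom_{\GL(E)}(E^{\otimes t}\otimes\Sigma^\lambda E,\Sigma^\nu E),
\]
and composition concatenates the tensors in $V$. By Pieri's rule, $M^{\nu/\lambda}$ has a basis of composites of one-box maps, indexed by the ways of building $\nu$ from $\lambda$ box by box. In particular, $\CK(S,T)=0$ unless $S\subseteq T$, and $\CK(S,T)=V$ if $T\setminus S$ is a single element.

\medskip

Let $T=S\sqcup\{i,j\}$. Let $f$ and $f'$ be the basis vectors of $M^{\lambda(T)/\lambda(S)}$ which pass through $\lambda(Si)$ and $\lambda(Sj)$, respectively. By Schur--Weyl duality, this space is the skew Specht module of $\lambda(T)/\lambda(S)$, and $f,f'$ is its Young basis. The contents of the two boxes differ by $d=2|i-j|\geq2$. Young's seminormal form~\cite{OV} states that the transposition $s\in\mathfrak S_2$ acts by
\[
f\cdot s=\varepsilon f+\gamma f'\quad\mbox{with }\varepsilon=\pm1/d\mbox{ and }\gamma\neq0.
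\]
So $f$ generates the module freely, and $v\mapsto f\otimes v$ is an isomorphism $V^{\otimes2}\to\CK(S,T)$. The same holds for $f'$. Moreover $\gamma f'\otimes v=f\otimes(s-\varepsilon)v$, that is,
\[
\theta=\gamma^{-1}(s-\varepsilon)\colon V\otimes V\to V\otimes V.
\]
The partial transpose of $s$ is the identity of $\End V$, and that of the identity is $\varphi\mapsto\tr(\varphi)\,\id$. Hence
\[
\mu(\varphi)=\gamma^{-1}\big(\varphi-\varepsilon\tr(\varphi)\,\id\big).
\]
This map is bijective unless $\varepsilon N=1$, which is excluded by $d\leq2n-2<N$.

\medskip

For arbitrary $S\subseteq T$ with $|T\setminus S|=t$, the character of the $\GL(V)$-module $\CK(S,T)$ is the skew Schur function of $t$ disconnected boxes. So $\dim\CK(S,T)=N^t$. Each ordering of $T\setminus S$ gives a composition map $V^{\otimes t}\to\CK(S,T)$, and the images of these maps span. By the case $t=2$, an image does not change when two neighbours in the ordering are swapped. Thus all images coincide, and all these maps are bijective. This proves (K1), and (K2) follows from Remark~\ref{rem:Cube}.
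\end{proof}

\begin{proof}[Proof of Theorem C]
Take $n=n_0$. Since Kapranov's sequence is full and strongly exceptional, the bundles $\Sigma^{\lambda(S)}\CU$ generate a segment of $\CD(X)$ equivalent to $\CD(\CK)$. Now apply Proposition~\ref{prop:GrassCube}, Theorem~\ref{thm:Cube} and Lemma~\ref{lem:Segment}.
\end{proof}

\section{Some remarks on the scope of the construction}
\label{sec:Remarks}
If $f\colon Y\to X$ is a morphism of varieties with $\mathrm Rf_*\CO_Y=\CO_X$, then $\mathrm Lf^*$ is fully faithful and carries phantoms to phantoms. This applies to flag bundles and to birational morphisms, such as the product of cross-ratios $\overline M_{0,n+3}\to(\P^1)^n$.

\begin{corollary}
The following varieties have a phantom in their derived category.
\begin{enumerate}
\item[\rm(i)] Every variety of partial flags in $\kk^N$ which involves a subspace of dimension $m$ with $n_0\leq m\leq N-n_0$.
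\item[\rm(ii)] The moduli space $\overline M_{0,n+3}$ of stable pointed rational curves for $n\geq n_0$.
\end{enumerate}
\end{corollary}

\begin{remark}
\label{rem:Parity}
On $(\P^1)^n$ we have $\chi(\CO(a),\CO(b))=\prod_i(b_i-a_i+1)$. Line bundles span $K_0$, so the Euler form is symmetric modulo $2$. Consequently $\dim\RHom(E,F)$ is even for every exceptional pair $(E,F)$. On the other hand, a $(-1)$-curve $C$ on Krah's surface gives the pair $(\CO,\CO(C))$ with $\chi=1$, and the quiver of~\cite{LS} has a pair of projectives with $\chi=5$. Hence neither of these two derived categories embeds into $\CD((\P^1)^n)$. The same argument shows that the factor $\overline\CK$ cannot be removed from Proposition~\ref{prop:Segre}.
\end{remark}

\begin{remark}
The integer $n_0$ depends on the triangulated spheres chosen in Lemma~\ref{lem:Realise}, and we have not estimated it. Since $\P^1\times\P^1$ has no phantoms~\cite{Pir}, the smallest $n$ for which $(\P^1)^n$ has one is at least $3$. Our method does not determine this number.
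\end{remark}

\end{document}
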